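# The sharp long-edge theorem for lattice polytopes, and Oda's conjecture for polytopes without triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $d$-dimensional lattice polytope whose edges all have lattice length at least $d-1$ has the integer decomposition property. The bound is optimal for every $d\ge 3$. The best previous bound was $2d(d+1)$. The same method proves Oda's conjecture, in every dimension, for smooth polytopes without triangular faces. It also gives the exact edge-length threshold for convex-normality, and shows that edges of length at least $(p+1)d$ force the syzygy property $N_p$.

## 1. Introduction

All polytopes are rational and lie in $\mathbb R^d$, and all faces are nonempty. We write $X_{\mathbb Z}=X\cap\mathbb Z^d$. An edge $[v,v+\ell u]$, with $u\in\mathbb Z^d$ primitive and $\ell>0$, has *length* $\ell$.

A lattice polytope $P$ has the *integer decomposition property* (IDP) if, for every $k\geq1$, each point of $(kP)_{\mathbb Z}$ is a sum of $k$ points of $P_{\mathbb Z}$. In toric geometry, $P$ corresponds to an ample line bundle $L$. The edge lengths are the degrees of $L$ on the invariant curves, and IDP means that $L$ gives a projectively normal embedding.

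### Previous results

**Dilates.** We will use the following classical theorem [EW; BGT, Prop. 1.3.3].

> **Dilation theorem.** If $R$ is a lattice polytope and $m\ge\dim R-1$ is a positive integer, then $mR$ has the IDP.

Hering, Schenck and Smith [HSS] extended it to syzygies: $mR$ satisfies $N_p$ when $m\ge \dim R-1+p$.

**Long edges.** It was conjectured at Oberwolfach in 2007 [HHM] that long edges suffice for the IDP of simple polytopes, even when the lengths have no common factor. Gubeladze [Gu] proved this for all lattice $d$-polytopes with edge lengths at least $4d(d+1)$. Haase and Hofmann [HH] lowered the bound to $2d(d+1)$.

Both papers use convex-normality. Put
$$G(P)=\bigcup_{v\text{ a vertex of }P}P\cap(v+\mathbb Z^d).$$
Then $P$ is *$k$-convex-normal* if $cP=G((c-1)P)+P$ for all rational $c\in[2,k]$. Gubeladze proved this property for edge lengths at least $kd(d+1)$. He left open whether there is a bound independent of $k$ [Gu, Remark 5.3(b)]. Haase and Hofmann obtained one for lattice polytopes.

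**Smooth polytopes.** A $d$-polytope is *smooth* if the primitive edge directions at each vertex form a basis of $\mathbb Z^d$. Oda's conjecture [Oda] says that smooth lattice polytopes have the IDP. A stronger form says that
$$P_{\mathbb Z}+Q_{\mathbb Z}=(P+Q)_{\mathbb Z}\tag{1}$$
for smooth lattice polytopes $P,Q$ with the same normal fan.

The stronger form is known for polygons [Fa] and for combinatorial products of simplices (see [CLL], which also describes earlier work of Ikeda and Curtis). The IDP in dimension three was proved in 2026. See Curtis and Liu [CL], who shorten a first proof communicated by Michałek.

### New results

Our main theorem says that the bound in the dilation theorem holds with no divisibility assumption.

**Theorem 1.** *A $d$-dimensional lattice polytope whose edges all have length at least $d-1$ has the IDP. For every $d\ge3$, this is false with $d-2$ in place of $d-1$.*

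For smooth polytopes, only the faces that are simplices need long edges.

**Theorem 2.** *For a smooth lattice polytope $P$, the following are equivalent.*

- (a) *Every face that is a $j$-dimensional simplex has edges of length at least $j$.*
- (b) *$P_{\mathbb Z}+P=2P$, that is, $P$ is $2$-convex-normal.*

*If they hold, then $P$ has the IDP. Any two such polytopes with the same normal fan satisfy* (1).

*In particular, both forms of Oda's conjecture hold, in every dimension, for smooth polytopes with no triangular $2$-face.*

The last statement covers every smooth polytope whose normal fan is a flag complex. Indeed, given a triangular face, take the facets containing it and the three facets cutting out its edges. These meet pairwise but have no common point.

**Theorem 3.** *Let $P,Q$ be rational $d$-polytopes with the same normal fan and all edge lengths at least $d$. Then $G(P)+Q=P+Q$. In particular, a rational $d$-polytope with edge lengths at least $d$ is $k$-convex-normal for every $k$. Neither statement holds with a smaller number in place of $d$.*

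**Theorem 4.** *Let $P$ be a lattice $d$-polytope and $p\ge0$. Work over a field of characteristic $0$ or greater than $p+1$. Then $P$ satisfies $N_p$ in each of the following cases:*

- (i) *all edges have length at least $(p+1)d$;*
- (ii) *$P$ is smooth, and every face that is a $j$-dimensional simplex has edges of length at least $(p+1)j$.*

Thus edge lengths at least $2d$ force the toric ideal to be generated by quadrics. For smooth polytopes without triangles, edge lengths at least $p+1$ give $N_p$ in every dimension. For dilates, [HSS] is stronger than (i). For $p\geq 1$, I know of no earlier bound in arbitrary dimension that depends only on edge lengths.

### Method

Writing $z=y+q$ with $y\in P_{\mathbb Z}$ and $q\in Q$ means finding a lattice point in $P\cap(z-Q)$. We show that a Minkowski average of parallelepipeds with integer edge vectors always contains a lattice point. This gives a *convex* set of decomposable points $z$ for each face of $P$. A topological lemma then shows that these sets cover $P+Q$, once we exhibit one suitable point for each chain of faces.

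## 2. Covering lemmas

**Lemma 5 (averaging).** *Let $\Lambda$ be a lattice of full rank in $\mathbb R^n$. For $i=1,\dots,N$ let*
$$\Pi_i=s_i+\sum_{j=1}^n[0,b_{ij}],$$
*where $s_i\in\mathbb R^n$ and $b_{i1},\dots,b_{in}\in\Lambda$ are linearly independent. Let $\lambda_i>0$ with $\sum_i\lambda_i=1$. Then $Z=\sum_i\lambda_i\Pi_i$ meets every coset $x+\Lambda$.*

*Proof.* The case $n=0$ is trivial. After translating, we may assume
$$Z=\sum_{i,j}\lambda_i\,[-b_{ij}/2,\ b_{ij}/2].$$
We will find an inner product for which the Voronoi cell of $\Lambda$ almost fits inside $Z$. The choice is the radial isotropic position of Barthe [Ba] and Forster [Fo].

For $t=(t_{ij})\in\mathbb R^{Nn}$ put
$$M(t)=\sum_{i,j}\lambda_ie^{t_{ij}}b_{ij}b_{ij}^{\mathsf T},\qquad f(t)=\log\det M(t)-\sum_{i,j}\lambda_it_{ij}.$$
For each $i$, the terms with first index $i$ sum to a positive definite matrix, and the other terms are positive semidefinite. Hence
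$$\det M(t)\ \ge\ \lambda_i^n\det(b_{i1},\dots,b_{in})^2\exp\Big(\sum_jt_{ij}\Big).$$
Taking logarithms and averaging with weights $\lambda_i$ shows that $f$ is bounded below.

For $\varepsilon>0$, the function $f(t)+\varepsilon\sqrt{1+|t|^2}$ therefore attains its minimum, and at that point $|\nabla f|\le\varepsilon$. We have
$$\frac{\partial f}{\partial t_{ij}}=\lambda_i\Big(e^{t_{ij}}\,b_{ij}^{\mathsf T}M(t)^{-1}b_{ij}-1\Big).$$
So for any $\eta\in(0,1)$ we can choose $t$ such that the inner product $\langle a,b\rangle=a^{\mathsf T}M(t)^{-1}b$ satisfies
$$e^{t_{ij}}\langle b_{ij},b_{ij}\rangle\le1+\eta\qquad\text{for all }i,j.$$

Let $\delta$ be a shortest vector of $x+\Lambda$ for this inner product. Comparing $\delta$ with $\delta\pm b_{ij}$ gives $|\langle b_{ij},\delta\rangle|\le\frac12\langle b_{ij},b_{ij}\rangle$. Therefore
$$\delta=M(t)M(t)^{-1}\delta=\sum_{i,j}\lambda_i\,e^{t_{ij}}\langle b_{ij},\delta\rangle\,b_{ij}\ \in\ (1+\eta)Z.$$
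The set $(x+\Lambda)\cap2Z$ is finite and $Z$ is closed. Letting $\eta\to0$ proves the lemma. ∎

For related work on lattice zonotopes with generators in general position, see [HM] and [HN, §4.4].

Let $F$ be a face of a polytope $P$. A *cell of $F$* is a parallelepiped
$$\Pi=s+\sum_{j=1}^{\dim F}[0,b_j]\ \subseteq F$$
whose edge vectors $b_j\in\mathbb Z^d$ are linearly independent. The point $s$ need not be integral. For a polytope $Q$, define
$$W_F(Q)=\operatorname{conv}\{z\in\mathbb R^d:\ z-\Pi\subseteq Q\text{ for some cell }\Pi\text{ of }F\}.$$

**Lemma 6.** *We have $W_F(Q)\subseteq G(P)+Q$.*

*Proof.* Write $z\in W_F(Q)$ as a convex combination $\sum_i\lambda_iz_i$, where $z_i-\Pi_i\subseteq Q$ for cells $\Pi_i$ of $F$. Let $v$ be a vertex of $F$. Apply Lemma 5 to the parallelepipeds $\Pi_i-v$ in the rational subspace parallel to $F$. It gives a point $y\in v+\mathbb Z^d$ with $y\in\sum_i\lambda_i\Pi_i\subseteq F$. Then $y\in G(P)$ and
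$$z-y\in\sum_i\lambda_i(z_i-\Pi_i)\subseteq Q.\qquad∎$$

The next lemma is of Knaster–Kuratowski–Mazurkiewicz type. A *chain* is a nonempty set of faces that is totally ordered by inclusion. The polytope itself counts as a face.

**Lemma 7 (chains).** *Let $R$ be a polytope, with a convex set $V_F$ assigned to each face $F$. Suppose that for every chain $\mathcal C$ there is a point $z_{\mathcal C}$ that lies in the largest face of $\mathcal C$ and in $V_F$ for all $F\in\mathcal C$. Then $R\subseteq\bigcup_FV_F$.*

*Proof.* The vertices of the second barycentric subdivision of $R$ correspond to chains. Its simplices correspond to nested sequences of chains $\mathcal C_0\subset\dots\subset\mathcal C_r$. Define $g:R\to R$ by sending the vertex $\mathcal C$ to $z_{\mathcal C}$ and extending affinely over each simplex.

If the vertex $\mathcal C$ lies in a face $F$, then the largest face of $\mathcal C$ is contained in $F$. Hence $g(F)\subseteq F$ for every face $F$. The straight-line homotopy from $g|_{\partial R}$ to the identity thus stays in $\partial R$. So $g|_{\partial R}$ has degree one, and $g$ is surjective.

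Given a simplex $\mathcal C_0\subset\dots\subset\mathcal C_r$, choose $F\in\mathcal C_0$. All the points $z_{\mathcal C_i}$ lie in the convex set $V_F$, so $g$ maps the simplex into $V_F$. ∎

## 3. Convex-normality

A *corner* of $P$ is a parallelepiped $v+\sum_{j=1}^r[0,u_j]$, where $v$ is a vertex and $u_1,\dots,u_r$ are linearly independent primitive edge directions at $v$. Call $P$ *deep* if it contains all its corners. Corners already appear in [Gu]. Smooth lattice polytopes that are deep are the "deeply smooth" polytopes of Crespo, Pelayo and Santos [CPS].

We use two simple facts.

- If $P$ is deep and $c\ge1$, then $cP$ is deep, because $P-v\subseteq c(P-v)$.
- If all edges of $P$ have length at least $d$, then $P$ is deep, because the corner above lies in $\operatorname{conv}(v,v+du_1,\dots,v+du_r)$.

**Proposition 8.** *If $P$ and $Q$ are deep and have the same normal fan, then $G(P)+Q=P+Q$.*

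*Proof.* Write $F'$ for the face of $Q$ corresponding to a face $F$ of $P$. The faces of $P+Q$ are the sums $F+F'$. Assign to $F+F'$ the convex set $W_F(Q)$. By Lemma 6, it suffices to check the hypothesis of Lemma 7.

Let $F_0\subset\dots\subset F_s$ be a chain, let $r=\dim F_s$, and let $v$ be a vertex of $F_0$. The edges of $F_i$ at $v$ span the linear space parallel to $F_i$. Extending bases step by step, we find primitive edge directions $u_1,\dots,u_r$ at $v$ such that, for each $i$, the first $\dim F_i$ of them form a basis of that space. They are also primitive edge directions of $Q$ at $v'$. Put
$$z=v+v'+u_1+\dots+u_r,\qquad \Pi_i=v+\sum_{j\le\dim F_i}[0,u_j].$$

Since $P$ is deep, $\Pi_i\subseteq P\cap\operatorname{aff}F_i=F_i$. So $\Pi_i$ is a cell of $F_i$, and $z\in\Pi_s+v'\subseteq F_s+F_s'$. Since $Q$ is deep,
$$z-\Pi_i\subseteq v'+\sum_{j\le r}[0,u_j]\subseteq Q.$$
Thus $z\in W_{F_i}(Q)$ for every $i$. ∎

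**Proof of Theorem 3.** The first statement follows from Proposition 8. The second is the first applied to the pair $((c-1)P,P)$.

For sharpness, let $0<\ell<d$ be rational and let $P$ be $\ell$ times the standard $d$-simplex. In barycentric coordinates,
$$cP=\Big\{x\in\mathbb R_{\ge0}^{d+1}:\ \sum_i x_i=c\ell\Big\}.$$
Choose a rational $\varepsilon\in(0,1)$ with $d(1-\varepsilon)>\ell$, and an integer $N$ with $c:=(d+1)(N-\varepsilon)/\ell\ge2$. Let $z=(N-\varepsilon,\dots,N-\varepsilon)\in cP$.

Every $y\in G((c-1)P)$ has at least $d$ integer coordinates. If $z-y\ge0$, then the coordinates of $z-y$ sum to at least $d(1-\varepsilon)>\ell$. Hence $z\notin G((c-1)P)+P$. ∎

## 4. The sharp bound

Convex-normality can fail when the edges have length $d-1$, so Theorem 1 needs a further argument. We use the dilation theorem near faces whose edge lengths are all divisible by $d-1$. On every other face, an edge of non-divisible length provides enough room for a cell.

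**Lemma 9.** *Let $m\ge2$ be an integer, and let $H$ be a lattice polygon whose edges have length at least $m$. Let $u,u'$ be the primitive edge directions at a vertex $v$. Suppose that the edge $e=[v,v+\ell u]$ has length $\ell$ not divisible by $m$. Then $H$ contains a parallelogram*
$$s+[0,u]+[0,mb],$$
*where $s\in e$ and $b$ is an integer vector not parallel to $u$, whose centre lies in $\operatorname{conv}(v,v+mu,v+mu')$.*

*Proof.* Choose lattice coordinates in the plane of $H$ such that $v=0$, $u=(1,0)$, and $H$ lies in the upper half-plane. Write $u'=(a,h)$. Let $(\tilde a,\tilde h)$ be the primitive direction of the other edge leaving $(\ell,0)$. Then $h,\tilde h\ge1$ and $\ell\ge m+1$.

The point $w=(m/h)u'$ lies on the edge in direction $u'$. It is the left endpoint of the horizontal chord of $H$ at height $m$. This chord has length at least $1$, by the following two cases.

- If $h=\tilde h=1$, its length is $\ell+m(\tilde a-a)$. This is a nonnegative integer not divisible by $m$.
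- Otherwise $H$ contains a point at height at least $2m$. By convexity, the chord has length at least $\ell/2\ge1$.

Hence $w+u\in H$.

Choose $\sigma\in[0,m)$ such that $w-\sigma u=mb$ with $b\in\mathbb Z^2$, and put $s=\sigma u$. Since $\sigma+1<m+1\le\ell$, both $s$ and $s+u$ lie on $e$. The parallelogram has vertices $s,\ s+u,\ w,\ w+u$, so it lies in $H$. Its centre is
$$\frac{\sigma+1}{2m}\,(mu)+\frac1{2h}\,(mu').$$
If $h=1$, then $\sigma=0$ and the two coefficients sum to $\frac1{2m}+\frac12\le1$. If $h\ge2$, they sum to at most $\frac{m+1}{2m}+\frac14\le1$. ∎

**Proof of Theorem 1.** For $d\le2$ the dilation theorem applies with factor $1$. Let $d\ge3$ and $m=d-1$. By induction on $k$, it suffices to prove
$$(kP)_{\mathbb Z}\subseteq P_{\mathbb Z}+((k-1)P)_{\mathbb Z}\qquad(k\ge2).\tag{2}$$

*Step 1: the convex sets.* For a vertex $v$ of $P$, let
$$P_v=\operatorname{conv}\big(P\cap(v+m\mathbb Z^d)\big).$$
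This is a lattice translate of $m$ times a lattice polytope, so it has the IDP by the dilation theorem. It contains $v+mu$ for every primitive edge direction $u$ at $v$.

Call a face *divisible* if the lengths of all its edges are divisible by $m$. In particular, vertices are divisible. If two vertices $v,w$ are joined by a path of divisible edges, then $P_v=P_w$. So the following sets are well defined:
$$V_F=\begin{cases}kP_v&\text{if $F$ is divisible, where $v$ is any vertex of $F$},\\ W_F((k-1)P)&\text{otherwise.}\end{cases}$$

Every lattice point of $V_F$ lies in the right side of (2). In the first case this follows from the IDP of $P_v$. In the second it follows from Lemma 6, since $G(P)=P_{\mathbb Z}$.

By Lemma 7 applied to $kP$, it remains to prove the following. For every chain $\mathcal C$ of faces of $P$, with largest face $T$, there is a point
$$z\in kT\cap\bigcap_{F\in\mathcal C}V_F.\tag{3}$$

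*Step 2: choosing an edge.* Let $v_0$ be a vertex of the smallest face of $\mathcal C$. If $T$ is divisible, then so is every face in $\mathcal C$, and $z=kv_0$ satisfies (3).

Otherwise, let $E$ be the smallest non-divisible face in $\mathcal C$. In the edge graph of $E$, take a shortest path from $v_0$ to an endpoint of a non-divisible edge of $E$. Call this endpoint $v$ and this edge $e$. The path uses only divisible edges, so $P_v=P_{v_0}$. Thus:

- every divisible $F\in\mathcal C$ has $V_F=kP_v$;
- every non-divisible $F\in\mathcal C$ contains $e$.

Let $u$ be the primitive direction of $e$ at $v$, and let $r=\dim T$. For a face $F\supseteq e$, consider the image of $\operatorname{cone}(F-v)$ modulo $\mathbb Ru$. It is a pointed cone whose extreme rays correspond to the $2$-faces of $F$ containing $e$. We extend bases of such rays step by step along the chain. This gives $2$-faces $H_2,\dots,H_r$ containing $e$ such that, for every non-divisible $F\in\mathcal C$, the faces $e,H_2,\dots,H_{\dim F}$ lie in $F$ and affinely span it.

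*Step 3: constructing a parallelepiped.* For $2\le j\le r$, Lemma 9 gives a parallelogram
$$R_j=s_j+[0,u]+[0,mb_j]\subseteq H_j$$
with $s_j\in e$ and centre in $P_v$. For $r<j\le d$, put $s_j=v$ and $R_j=v+[0,u]$. This segment also has its centre in $P_v$.

There are exactly $m=d-1$ sets $R_2,\dots,R_d$. Their Minkowski average is
$$\Pi=\frac1m\sum_{j=2}^dR_j=s+[0,u]+\sum_{j=2}^r[0,b_j],\qquad s=\frac1m\sum_{j=2}^d s_j\in e.$$
By convexity, $\Pi\subseteq T$, and the centre $c$ of $\Pi$ lies in $P_v$.

*Step 4: the point.* Put $z=2c+(k-2)v$. Then $z/k$ is a convex combination of $c$ and $v$, so $z\in kT\cap kP_v$. In particular, $z\in V_F$ for every divisible $F\in\mathcal C$.

For a non-divisible $F\in\mathcal C$, let
$$\Pi_F=s+[0,u]+\sum_{j=2}^{\dim F}[0,b_j].$$
Its edge vectors are linearly independent by the choice of the $H_j$. It lies in $\Pi\cap\operatorname{aff}F\subseteq F$, so it is a cell of $F$. Since $\Pi$ is symmetric about $c$,
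$$z-\Pi_F\subseteq(2c-\Pi)+(k-2)v=\Pi+(k-2)v\subseteq(k-1)P.$$
Hence $z\in V_F$. This proves (3), and therefore (2).

*Sharpness.* It is well known that $d-2$ fails already for dilated simplices. We include an example. Let $d\ge3$, $m=d-1$, and
$$g=\Big(1-\frac1m,\dots,1-\frac1m,\frac1m\Big),\qquad\Lambda=\mathbb Z^d+\mathbb Zg.$$
The simplex $P=(d-2)\operatorname{conv}(0,e_1,\dots,e_d)$ has edge lengths at least $d-2$ with respect to $\Lambda$. The coordinates of $g$ sum to $d-2+\frac1m$, so $g\in2P\setminus P$.

Suppose $g$ were a sum of two points of $P\cap\Lambda$. One of them, say $y$, would have last coordinate $1/m$. Then $y\equiv g \pmod{\mathbb Z^d}$ and $y\ge0$, so $y\ge g$ in every coordinate. This contradicts $y\in P$. ∎

## 5. Smooth polytopes

**Lemma 10.** *Let $P$ be a smooth rational $d$-polytope in which every face that is a $j$-dimensional simplex has edges of length at least $j$. Then $P$ is deep.*

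*Proof.* Fix a linear functional $\xi$. For a vertex $v$ with primitive edge directions $u_1,\dots,u_d$, let $S=\{j:\xi(u_j)<0\}$. The minimum of $\xi$ on the full corner at $v$ is
$$\varphi(v)=\xi(v)+\sum_{j\in S}\xi(u_j).$$
It suffices to show that $\varphi(v)\ge\min_P\xi$ for all $v$ and $\xi$. This is clear if $S=\emptyset$. If $S\neq\emptyset$, we will find a vertex $v'$ with $\xi(v')<\xi(v)$ and $\varphi(v')\le\varphi(v)$. The claim then follows by induction over the vertices, ordered by $\xi$.

Use coordinates $x=v+\sum_jt_ju_j$, and let $\ell_j$ be the length of the edge in direction $u_j$. Choose $i\in S$ with $\ell:=\ell_i$ minimal. The vertex $v+\ell u_i$ lies on the facets $t_j=0$ for $j\ne i$, and on exactly one other facet $\Phi$. By smoothness at that vertex, the inequality defining $\Phi$ has the form
$$\ell+\sum_jc_jt_j\ge0,\qquad c_j\in\mathbb Z,\quad c_i=-1.$$

For $j\in S$, evaluating at $v+\ell_ju_j$ gives $c_j\ge-\ell/\ell_j\ge-1$. Put $J=\{j\in S:c_j=-1\}$. Then $\ell_j=\ell$ for $j\in J$, and $c_j\ge0$ for $j\in S\setminus J$.

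Consider the face of $P$ given by $t_j=0$ for all $j\notin J$. It is contained in the simplex $\{t_j\ge0,\ \sum_{j\in J}t_j\le\ell\}$ and contains all its vertices. So it equals that simplex, and the hypothesis gives $\ell\ge|J|$.

Choose $h\in J$ with $\xi(u_h)$ minimal, and let $v'=v+\ell u_h$. This vertex lies on $\Phi$. Its primitive edge directions are therefore $-u_h$ and $u_j+c_ju_h$ for $j\ne h$. We have $\xi(v')<\xi(v)$, and
$$\begin{aligned}\varphi(v')&\le\xi(v)+\ell\,\xi(u_h)+\sum_{j\in S\setminus J}\xi(u_j+c_ju_h)\\&\le\xi(v)+\sum_{j\in J}\xi(u_j)+\sum_{j\in S\setminus J}\xi(u_j)=\varphi(v).\qquad∎\end{aligned}$$

**Proof of Theorem 2.** Assume (a). By Lemma 10, $P$ is deep. Proposition 8 gives $P_{\mathbb Z}+Q=P+Q$ for every deep $Q$ with the same normal fan. Intersecting with $\mathbb Z^d$ gives (1). Taking $Q=(k-1)P$ for $k\geq 2$ gives (b) and the IDP.

Conversely, assume (b). This property passes to faces. A $j$-dimensional simplex face of a smooth lattice polytope is an integer multiple of a unimodular simplex. In barycentric coordinates it is
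$$F=\Big\{x\in\mathbb R^{j+1}_{\ge0}:\ \sum_i x_i=\ell\Big\}.$$
Suppose $\ell<j$, and put $\theta=(\ell+1)/(j+1)<1$. Then $z=(\ell-1+\theta,\theta,\dots,\theta)$ lies in $2F$. Every integer vector $y\le z$ has coordinate sum at most $\ell-1$. So $z\notin F_{\mathbb Z}+F$, a contradiction.

Finally, if $P$ has no triangular $2$-face, then its only simplex faces are vertices and edges. So (a) holds for $P$ and for every lattice polytope with the same normal fan. ∎

## 6. Syzygies

Let $K$ be a field and $A=P_{\mathbb Z}$. Let $\mathcal R=\bigoplus_{k\ge0}K[(kP)_{\mathbb Z}]$ be the Ehrhart ring, regarded as a graded module over $\mathcal S=K[x_y:y\in A]$. Property $N_p$ means that
$$\operatorname{Tor}^{\mathcal S}_s(\mathcal R,K)_k=0\qquad\text{for }0\le s\le p\text{ and }k\ge s+2.$$
Thus $N_0$ is the IDP, and $N_1$ adds that the toric ideal is generated by quadrics.

In both cases of Theorem 4, the polytope $\frac1{p+1}P$ is deep, by Section 3 or Lemma 10. So the theorem follows from the next proposition. The idea of deriving syzygies from a fractional surjectivity statement comes from the theory of abelian varieties; see Caucci [Ca].

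We use the Vietoris–Begle theorem [Be] in the following form. If every fibre of a surjective piecewise linear map of compact polyhedra has zero reduced $K$-homology in degrees $\le n$, then the map induces isomorphisms on $K$-homology in degrees $\le n$.

**Proposition 11.** *Let $P$ be a lattice polytope such that $\frac1{p+1}P$ is deep. If $(p+1)!$ is invertible in $K$, then $P$ satisfies $N_p$.*

*Proof.* Fix $0\le s\le p$, $k\ge s+2$ and $z\in(kP)_{\mathbb Z}$. Put $q=s+1$. The Koszul complex of $\mathcal R$ in multidegree $(z,k)$ is the augmented chain complex of the simplicial complex
$$\Delta=\Big\{Y\subseteq A:\ |Y|\le k,\ \ z-\sum_{y\in Y}y\in(k-|Y|)P\Big\}.$$
So we must show that $\widetilde H_{q-2}(\Delta;K)=0$. For $q=1$, this means that $\Delta$ has a vertex.

*Step 1: a coloured complex.* Let $\Gamma$ be the simplicial complex whose faces are the sets $\sigma=\{(i,y_i):i\in I\}$, with $I\subseteq\{1,\dots,q\}$ and $y_i\in A$, such that
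$$z-\sum_{i\in I}y_i\in(k-|I|)P.$$
We first show that $\widetilde H_{q-2}(\Gamma;K)=0$.

Let $Q=\frac{k-q}{q}P$. Since $\frac{k-q}q\ge\frac1{p+1}$, both $P$ and $Q$ are deep. Proposition 8 gives
$$A+Q=\tfrac kqP.\tag{4}$$
Consider the nonempty polytope
$$\Omega=\Big\{(z_1,\dots,z_q)\in\big(\tfrac kqP\big)^q:\ z_1+\dots+z_q=z\Big\}.$$
For any set $\sigma=\{(i,y_i):i\in I\}$ with $y_i\in A$, let $\Omega_\sigma\subseteq\Omega$ be the convex subset on which $z_i\in y_i+Q$ for all $i\in I$. Since
$$|I|\,Q+(q-|I|)\tfrac kqP=(k-|I|)P,$$
the set $\Omega_\sigma$ is nonempty exactly when $\sigma\in\Gamma$.

Write $\|\sigma\|$ for the geometric simplex of $\sigma$, and form the compact polyhedron
$$X=\bigcup_{\emptyset\ne\sigma\in\Gamma}\Omega_\sigma\times\|\sigma\|\ \subseteq\ \Omega\times\|\Gamma\|.$$
The two projections have the following fibres.

- The fibre of $X\to\|\Gamma\|$ over a relative interior point of $\|\sigma\|$ is $\Omega_\sigma$. It is nonempty and convex.
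- The fibre of $X\to\Omega$ over $(z_1,\dots,z_q)$ is the join of the $q$ finite sets $\{y\in A:z_i\in y+Q\}$. These sets are nonempty by (4), so the join has zero reduced homology in degrees $\le q-2$.

In particular, $\Gamma$ has a vertex. By the Vietoris–Begle theorem,
$$\widetilde H_{q-2}(\Gamma;K)\cong\widetilde H_{q-2}(X;K)\cong\widetilde H_{q-2}(\Omega;K)=0.$$

*Step 2: forgetting colours.* The rule $(i,y)\mapsto y$ defines a simplicial map $\pi:\Gamma\to\Delta$. On oriented faces of $\Delta$ with $j\le q$ vertices, define
$$\iota[y_1,\dots,y_j]=\frac{(q-j)!}{q!}\sum_{\alpha}\big[(\alpha(1),y_1),\dots,(\alpha(j),y_j)\big],$$
where $\alpha$ runs over the injections $\{1,\dots,j\}\to\{1,\dots,q\}$.

An injection defined on $j-1$ of the indices has $q-j+1$ extensions, so $\iota$ commutes with the boundary operator. Also $\pi\iota$ is the identity. If $\gamma$ is a reduced $(q-2)$-cycle of $\Delta$, then Step 1 gives $\iota\gamma=\partial\beta$ for some chain $\beta$ of $\Gamma$. Hence $\gamma=\partial(\pi\beta)$. ∎

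## 7. What remains open

Theorem 2 identifies exactly the smooth polytopes for which convex-normality can prove Oda's conjecture. It does not settle the conjecture for polytopes with a face $\ell\Delta_j$, where $\Delta_j$ is a unimodular $j$-simplex and $\ell<j$. We also do not claim that Theorem 4 is optimal. Theorem 1 and [HSS] suggest that edge lengths at least $d-1+p$ should imply $N_p$.
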